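# First-order model checking beyond bounded arity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Adler and Weyer proved that first-order formulae of bounded first-order tree-width can be evaluated in fixed-parameter time. Their condition, like its later refinements, bounds the number of variables in an atom. We remove this restriction for all of first-order logic, using a stratified form of adaptive width. For classes specified by quantifier prefixes and hypergraphs, our condition is also necessary unless FPT = W[1]. The proof requires counting homomorphisms exactly on classes of bounded submodular width, which was an open problem. We also prove Adler and Weyer's conjecture that their translation needs a non-elementary blow-up.

## 1. Introduction

Structures are finite and relational, and relations are given as lists of tuples. We write $N\ge2$ for the size of the structure and $A$ for its universe. The letter $f$ denotes a computable function, not always the same one. FPT means fixed-parameter tractable, with the length of the formula as parameter.

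### 1.1 Previous results

**Full first-order logic.** Adler and Weyer [AW] translate a formula of first-order tree-width $\mathrm{fotw}(\varphi)<k$ into the $k$-variable fragment. This evaluates it in time $f(|\varphi|)N^{\mathrm{fotw}(\varphi)+O(1)}$. Chen [C] introduced *thickness* and showed that it characterises FPT for "graph-like" classes of bounded arity. Optimal variable-saving rewritings are studied in [CM, CMT]. All these methods pass through formulae with boundedly many variables.

**Unbounded arity.** Here the known results concern fragments. Marx [M13] proved that conjunctive queries over a class of hypergraphs are FPT exactly when the class has bounded submodular width, or equivalently bounded adaptive width. His lower bound assumes the Exponential Time Hypothesis. Lanzinger [L] recently obtained it from FPT ≠ W[1]. Sufficient conditions of hypertree-width type are known for guarded formulae [GLS], quantified conjunctive queries [ANR], and conjunctive queries with negation [CI, Neg].

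**Counting.** Counting homomorphisms is FPT for bounded fractional hypertree width [GM], m-width [JR], or #-submodular width [A+]. Whether bounded submodular width suffices is stated as open in [L, Mot]. Lanzinger [L] settles the cases of bounded incidence degeneracy and bounded independence number.

Adler and Weyer ask for the largest fragment of first-order logic to which hypertree methods extend. They also conjecture that their translation has an unavoidable non-elementary blow-up, and ask whether some other algorithm can avoid it.

### 1.2 The width

Consider a prenex formula
$$\varphi=Q_1X_1\cdots Q_qX_q\,\theta$$
with alternating quantifier blocks $X_1,\dots,X_q$ and free variables $X_0$. Variables in $X_i$ have *level* $i$. Any other formula is first put in negation normal form, its variables are renamed apart, and its quantifiers are pulled out in order of alternation depth.

Regard the matrix $\theta$ as a Boolean function of its atoms. For a set $F$ of atoms, let $\theta_F$ be the function obtained by setting all atoms outside $F$ to false. Call $F$ **essential** if $\theta_F$ depends on every atom of $F$.

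Write $V(e)$ for the set of variables of an atom $e$, and $V(F)=\bigcup_{e\in F}V(e)$. The *primal graph* of $F$ joins two variables if they occur in a common atom of $F$. A weighting $\nu:V(F)\to\mathbb R_{\ge0}$ is *independent* if $\nu(V(e))\le1$ for all $e\in F$.

A linear order on $V(F)$ is *admissible* if levels are non-decreasing along it. For such an order, $\mathrm{bag}(v)$ consists of $v$ and all $u<v$ joined to $v$ by a path whose inner vertices are all greater than $v$. With $\nu$ independent and $<$ admissible, define
$$\mathrm{aw}(F)=\max_\nu\min_<\max_v\nu(\mathrm{bag}(v)),\qquad 
\mathrm{fw}(F)=\min_<\max_\nu\max_v\nu(\mathrm{bag}(v)).$$
Clearly $\mathrm{aw}\le\mathrm{fw}$. With a single level, these are adaptive width [M11] and fractional hypertree width.

Finally, $\mathrm{aw}(\varphi)$ and $\mathrm{fw}(\varphi)$ are the maxima over all essential sets $F$, taken to be at least 1.

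### 1.3 New results

**Theorem 1.** There is an algorithm that, given a first-order formula $\varphi$ and a structure, runs in time $f(|\varphi|)N^{c}$, where
$$c=\min\{\,\mathrm{fw}(\varphi)+O(1),\ O(w\log 2w)\,\},\qquad w=\mathrm{aw}(\varphi).$$
It counts the satisfying assignments of $\varphi$, and in particular decides sentences. Afterwards, any given assignment can be tested in time $f(|\varphi|)\log^{O(1)}N$.

A *prefixed hypergraph* $(\Pi,F)$ is a quantifier prefix $\Pi$ together with a family $F$ of nonempty sets of its variables. The definition of $\mathrm{aw}(F)$ applies unchanged. For a class $\mathcal C$ of prefixed hypergraphs, let $\mathrm{FO}(\mathcal C)$ consist of the sentences $\Pi\,\theta$, for $(\Pi,F)\in\mathcal C$, in which each atom is unary or has its variable set in $F$.

**Theorem 2.** Assume FPT ≠ W[1], and let $\mathcal C$ be recursively enumerable. Model checking for $\mathrm{FO}(\mathcal C)$ is FPT if and only if
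$$\sup\{\mathrm{aw}(F'):(\Pi,F)\in\mathcal C,\ F'\subseteq F\}<\infty .$$

**Theorem 3.** The homomorphisms from a structure $\mathcal P$ of adaptive width at most $w\ge1$ to a structure of size $N$ can be counted in time $f(\|\mathcal P\|)N^{O(w\log2w)}$. Hence, if FPT ≠ W[1], counting homomorphisms is FPT for a recursively enumerable class of pattern hypergraphs exactly when the class has bounded submodular width.

**Theorem 4.** Consider the sentences $\varphi$ with $\mathrm{fotw}(\varphi)\le1$.

- **(a)** For no $k$ and no elementary function $s$ does every such sentence have a $k$-variable equivalent of length at most $s(|\varphi|)$. This holds even for equivalence on finite structures.
- **(b)** Unless FPT = AW[∗], these sentences cannot be evaluated in time $s(|\varphi|)N^{O(1)}$ for any elementary $s$.

Part (a) proves the Adler–Weyer conjecture unconditionally, even when any fixed number of extra variables is allowed.

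### 1.4 Scope of Theorem 1

*Boundedly many variables.* Order the variables by level, extending the nesting order of the original quantifiers. Variables in a common atom are nested. So, for a bound variable $v$, every member of $\mathrm{bag}(v)$ is free in the scope of $v$. For a free variable $v$, the bag lies in $X_0$. Thus $k$-variable formulae have $\mathrm{fw}\le k$. Applied after the rewritings of [AW, C, CM], Theorem 1 therefore covers all their tractable classes, and it recovers the exponent $\mathrm{fotw}+O(1)$.

*Guarded sentences.* If an essential set uses a variable, it contains all guards of that variable's quantifier. So $k$-guarded sentences also have $\mathrm{fw}\le k$.

*Conjunctive queries.* The only nonempty essential set is the set of all atoms. Theorem 1 thus covers all of Marx's FPT classes, including those of unbounded fractional hypertree width.

*Unrestricted alternation, negation and arity.* Take any prefix on $x_1,\dots,x_n$ and any Boolean combination of atoms of the form $R(x_i,x_{i+1},\dots,x_j)$. For every $F$, each bag of the natural order lies within one atom of $F$. So these sentences have width 1, although their first-order tree-width and thickness are unbounded.

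Theorem 2 concerns classes in which the matrix is arbitrary; it does not classify all sets of sentences. Theorem 3 does not settle whether counting is possible with exponent exactly the submodular width (see [BG]).

## 2. Exact counting

A *guarded graph* $(G,H)$ is a graph $G$ on a set $V$, together with a family $H$ of cliques, called *guards*, that cover $V$. A weighting of $V$ is independent if each guard has weight at most 1. Let $\mathrm{aw}(G,H)$ be the least $w$ such that, for every independent $\nu$, some tree decomposition of $G$ has all bags of weight at most $w$. Throughout this section, $w\ge\max\{1,\mathrm{aw}(G,H)\}$.

The use of ordered marginals and dyadic rounding below is adapted from Marx [M13]. The minimax step appears in [L], and ball growing is used for hypergraph separators in [K+]. The new point is that the argument needs only degree statistics of the *individual input relations*. Partitioning those relations partitions the solutions, and this permits exact counting.

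### 2.1 Degree systems

A *degree system* consists of numbers $\delta_e(v\mid U)\ge0$, for $e\in H$, $v\in e$ and $U\subseteq e\setminus\{v\}$, with two properties:

- they are non-increasing in $U$;
- for every ordering $v_1,\dots,v_r$ of $e$, we have $\sum_j\delta_e(v_j\mid\{v_1,\dots,v_{j-1}\})\le1$.

For $v\notin S$, put $\delta(v\mid S)=\min_{e\ni v}\delta_e(v\mid S\cap e)$. Given an ordering of a set $S$, the *marginal* of $v\in S$ is $\delta(v\mid\{u\in S:u<v\})$. The *cost* $c(S)$ is the least sum of marginals over all orderings of $S$.

Two facts follow directly.

- **(D1)** $\delta(v\mid S)$ is at most 1, is non-increasing in $S$, and depends only on the neighbours of $v$ in $S$. Concatenating orderings gives $c(S\cup T)\le c(S)+c(T)$.
- **(D2)** The marginals of any ordering of any set, extended by zero, form an independent weighting.

**Lemma 5.** For every degree system and every probability measure $\mu$ on $V$, there is a set $S$ with $c(S)=O(w\log 2w)$ such that each component of $G-S$ has mass at most $0.95$.

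*Proof.* **Step 1: a metric.** Call $B\subseteq V$ *halving* if all components of $G-B$ have mass at most $1/2$. Every tree decomposition has a halving bag. So for each independent $\nu$, some halving set has weight at most $w$.

The independent weightings form a compact convex set. By the minimax theorem, there is a random halving set $B$ with $\mathbb E\,\nu(B)\le w$ for all independent $\nu$. Put $x(v)=\Pr[v\in B]+1/|V|$. Then
$$\sum_v x(v)\nu(v)\le2w\quad\text{for all independent }\nu.\tag{1}$$

Let $\varepsilon=1/42$ and $S^*=\{v:x(v)>\varepsilon\}$. By (D2) and (1), $c(S^*)\le2w/\varepsilon$. We are done unless $G-S^*$ has a component $G'$ of mass greater than $0.95$.

Give each edge $uv$ of $G'$ the length $(x(u)+x(v))/2$, which lies in $(0,\varepsilon]$. All distances and closed balls below are taken in $G'$.

A path of length at most $6\varepsilon$ has total $x$-weight at most $7\varepsilon=1/6$. It therefore avoids $B$ with probability at least $5/6$. So each point of $\mathrm{Ball}(z,6\varepsilon)$ lies in the component of $z$ in $G-B$ with probability at least $5/6$. As $B$ is halving,
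$$\mu(\mathrm{Ball}(z,6\varepsilon))\le0.6\quad\text{for every }z.\tag{2}$$

**Step 2: a small net.** Let $Z$ be a maximal set of vertices at pairwise distance greater than $5\varepsilon$. We claim that $|Z|\le4w/\varepsilon$.

Suppose $|Z|\ge2$. For each $z\in Z$, take a shortest path to another point of $Z$, and let $P_z$ be its longest initial segment of length at most $2\varepsilon$. This segment is an induced path of length greater than $\varepsilon$, so $x(P_z)>\varepsilon$.

Different segments are at distance greater than $\varepsilon$, so they are disjoint and non-adjacent. Every guard therefore contains at most two vertices of $\bigcup_zP_z$. Apply (1) to the weighting that is $1/2$ on this union and zero elsewhere. The claim follows.

**Step 3: two distant sets.** Let $L$ be the least integer with $1.1^L>20|Z|$, and put $\Delta=\varepsilon/L$. Then $1/\Delta=O(\log2w)$.

Start with $U=V(G')$, and repeat the following while $\mu(U)>0.05$. The balls of radius $5\varepsilon$ around $Z$ cover $G'$. So we can choose $z\in Z$ such that the numbers
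$$m_j=\mu\bigl(U\cap\mathrm{Ball}(z,5\varepsilon+j\Delta)\bigr)$$
satisfy $m_0\ge1/(20|Z|)$. Since $m_L\le1$, some $j<L$ has $m_{j+1}\le1.1m_j$. Declare $U\cap\mathrm{Ball}(z,5\varepsilon+j\Delta)$ a *cluster*, and delete $\mathrm{Ball}(z,5\varepsilon+(j+1)\Delta)$ from $U$.

The resulting clusters are at pairwise distance greater than $\Delta$. Their total mass exceeds $0.9/1.1>0.8$, and by (2) each has mass at most $0.6$. Add clusters to a set $T_1$ until its mass reaches $0.1$, and let $T_2$ be the union of the others. Both sets have mass at least $0.1$, and their distance exceeds $\Delta$.

**Step 4: rounding.** For $v\in V(G')$, let $g(v)$ be its distance from $T_1$. Let $\ell(v)$ be the integer power of 2 in $[x(v),2x(v))$, and put $n(v)=\lfloor g(v)/\ell(v)\rfloor$.

Let $J(v)$ be the closed interval with centre $n(v)\ell(v)$, and with radius $6\ell(v)$ if $n(v)$ is even and $5\ell(v)$ if it is odd. This interval contains $g(v)$ and has length at most $24x(v)$.

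Order $V(G')$ by decreasing $\ell$. For equal $\ell$, put even $n$ before odd $n$. We claim that
$$u,v\text{ adjacent and }u<v\quad\Longrightarrow\quad J(v)\subseteq J(u).\tag{3}$$
Indeed, $|g(u)-g(v)|\le\ell(u)$, and there are two cases.

- If $\ell(u)=\ell(v)$, then $|n(u)-n(v)|\le1$. Either the intervals coincide, or $n(u)$ is even, $n(v)$ is odd, and the centres are $\ell(u)$ apart.
- If $\ell(u)\ge2\ell(v)$, the centres are at most $2\ell(u)$ apart, and $J(v)$ has radius at most $3\ell(u)$.

For $t\in(0,\Delta)$, let $S_t=\{v\in V(G'):t\in J(v)\}$. Along any path from $T_1$ to $T_2$ in $G'$, consecutive intervals intersect. The first contains 0, and the last contains a number greater than $\Delta$. So $S_t$ meets the path.

Let $\nu$ be the marginals of our ordering of $V(G')$. By (3), $S_t$ contains all earlier neighbours of its members. By (D1), restricting the ordering to $S_t$ does not change their marginals, so $c(S_t)\le\nu(S_t)$. For uniformly random $t$, (D2) and (1) give
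$$\mathbb E\,c(S_t)\le\sum_v\nu(v)\frac{24x(v)}{\Delta}\le\frac{48w}{\Delta}.$$

Fix $t$ with $c(S_t)\le48w/\Delta$, and take $S=S^*\cup S_t$. Each component of $G-S$ misses $T_1$ or $T_2$, so it has mass at most $0.9$. ∎

**Lemma 6.** For every degree system, $G$ has a tree decomposition in which each bag is contained in a set of cost $O(w\log2w)$.

*Proof.* Let $\sigma$ be the cost bound in Lemma 5, and put $\kappa=20(\sigma+1)$. We first show that for every $W$ with $c(W)\le\kappa$ there is a set $S$ with $c(S)\le\sigma$ and
$$c\bigl(S\cup(D\cap W)\bigr)\le\kappa-1\quad\text{for each component $D$ of }G-S.\tag{4}$$

Let $\nu$ be the marginals of an optimal ordering of $W$. Apply Lemma 5 to $\nu/c(W)$, or take $S=\emptyset$ if $c(W)=0$. Order $S$ optimally, and follow it by $D\cap W$ in the order inherited from $W$.

Every neighbour of a vertex $v\in D\cap W$ lies in $S\cup D$. So all neighbours that preceded $v$ in $W$ still precede it, and its marginal is at most $\nu(v)$. The total is at most $\sigma+0.95\kappa=\kappa-1$, which proves (4).

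Write $\Gamma(C)$ for the set of neighbours of $C$ outside $C$. We prove the following by induction on $|C|$:

> If $C$ is nonempty and connected, and $\Gamma(C)$ lies in a set $W_0$ of cost at most $\kappa-1$, then $G[C\cup\Gamma(C)]$ has a tree decomposition whose root bag contains $\Gamma(C)$ and whose bags each lie in a set of cost at most $\kappa+\sigma$.

Pick $v\in C$, put $W=W_0\cup\{v\}$, and take $S$ from (4). Use the root bag
$$R=\Gamma(C)\cup\bigl(C\cap(S\cup\{v\})\bigr)\subseteq W\cup S.$$
Each component $C'$ of $G[C\setminus R]$ lies in a component $D$ of $G-S$. It satisfies $\Gamma(C')\subseteq R$, and hence $\Gamma(C')\subseteq S\cup(D\cap W)$. By (4), the induction hypothesis applies to $C'$. Attach its decomposition below $R$.

Applying this statement to the components of $G$, with $W_0=\emptyset$, proves the lemma. ∎

### 2.2 The counting algorithm

**Proposition 7.** Suppose we are given $(G,H)$, relations $R_e\subseteq A^e$ for $e\in H$ with $|A|,|R_e|\le N$, and $p$ tests, each depending only on the values on a clique of $G$. Then the assignments $V\to A$ satisfying all relations and tests can be counted with $f(|V|+|H|+p)N^{O(w\log2w)}$ steps and test evaluations.

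*Proof.* We partition each relation by degrees, as in [JR]. For $t\in R_e$ and $U\subseteq e$, let
$$\lambda_U(t)=\bigl\lfloor\log_2|\{t'\in R_e:t'|_U=t|_U\}|\bigr\rfloor .$$
Group the tuples of $R_e$ into classes according to the vector $(\lambda_U(t))_{U\subseteq e}$.

There are at most $(1+\log_2N)^{|H|2^{|V|}}\le f(|V|+|H|)\,N$ ways to choose one nonempty class $R'_e$ for each guard. Each solution belongs to exactly one choice. It therefore suffices to count the solutions for a fixed choice.

Let $D_e(v\mid U)\ge1$ be the largest number of values taken on $v$ by tuples of $R'_e$ that agree on $U$. It is non-increasing in $U$. Each such value accounts for at least $2^{\lambda_{U\cup\{v\}}}$ tuples of $R_e$, out of fewer than $2^{\lambda_U+1}$. Therefore
$$D_e(v\mid U)\le2^{\lambda_U-\lambda_{U\cup\{v\}}+1}.$$
Along any ordering of $e$, the product of these bounds telescopes to at most $\Lambda=2^{|V|}N$. Hence $\delta_e=\log_\Lambda D_e$ is a degree system. Find a decomposition as in Lemma 6, with the supersets of its bags and their orderings, by exhaustive search.

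For each superset $S$, build a table of assignments one variable at a time, following its optimal ordering. To extend an assignment to $v$, use the values allowed by the class $R'_e$ that attains the minimum in the marginal of $v$. The table has at most $\Lambda^{c(S)}$ rows and contains the restriction of every solution. Project it onto the bag.

Every clique lies in a bag, so we can enforce each $R'_e$ and each test by filtering one table. An assignment is now a solution exactly when all its restrictions lie in the tables. The usual dynamic programming over the tree counts these assignments. ∎

Taking $G$ to be the primal graph of $H$, with no tests, gives the algorithm of Theorem 3. Adaptive width is at most submodular width. The dichotomy in Theorem 3 therefore follows from the next result, which we also use in Section 5.

**Fact 8** ([L], building on [M13]). Deciding conjunctive queries whose hypergraphs belong to a recursively enumerable class of unbounded submodular width is W[1]-hard.

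## 3. Separating the levels

Let $F$ be a set of atoms, and let $0\le i\le q+1$. Join two atoms if they share a variable of level at least $i$. The resulting connected components are the *$i$-components* of $F$. The *boundary* $\partial_iP$ of an $i$-component $P$ is the set of its variables of level less than $i$.

For $i\le q$, define a guarded graph $(G_i(F),H_i(F))$ on $V(F)\cap X_i$:

- two vertices are adjacent if they lie in the boundary of a common $(i+1)$-component;
- the guards are the nonempty sets $V(e)\cap X_i$, for $e\in F$.

Equivalently, two vertices are adjacent if the primal graph has a path between them whose inner vertices all have level greater than $i$. Put
$$\alpha(F)=\max_i\mathrm{aw}(G_i(F),H_i(F)),\qquad\beta(F)=\max_{i,P,\nu}\nu(\partial_iP),$$
where $\nu$ ranges over the independent weightings of $F$.

**Lemma 9.** $\max\{\alpha(F),\beta(F)\}\le\mathrm{aw}(F)\le\alpha(F)+\beta(F)$.

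*Proof.* Fix an admissible order and an $i$-component $P$. If $P$ has variables of level at least $i$, they induce a connected subgraph, and $\partial_iP$ lies in the bag of the first of them. Otherwise $P$ is a single atom, and its variables lie in the bag of the last one. Thus $\beta\le\mathrm{aw}$.

For $v\in V(F)\cap X_i$, the set $\mathrm{bag}(v)\cap X_i$ is exactly the bag of $v$ in $G_i(F)$ under the induced order. The rest of $\mathrm{bag}(v)$ lies in $\partial_iP$, where $P$ is the $i$-component using $v$.

We use the standard correspondence between orders and tree decompositions. The bags of an order form a tree decomposition. Conversely, each tree decomposition yields an order whose bags are subsets of its bags.

Independent weightings of $H_i(F)$ extend by zero to $F$, which gives $\alpha\le\mathrm{aw}$. For the upper bound, restrict a given independent weighting of $F$ to each level, choose an optimal order on each $G_i(F)$, and concatenate these orders. Every bag then has weight at most $\alpha+\beta$. ∎

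## 4. Proof of Theorem 1

Subformulae can define relations too large to store. Instead, we store Feferman–Vaught-style types, called colours, for those boundary assignments that are consistent with an essential set of atoms. We compute the colours by inclusion–exclusion.

### 4.1 Essential sets

Let $\mathrm{ess}(S)$ be the set of atoms on which $\theta_S$ depends. Then $\theta_S=\theta_{\mathrm{ess}(S)}$, so $\mathrm{ess}(S)$ is essential. Also, $S\subseteq S'$ implies $\mathrm{ess}(S)\subseteq\mathrm{ess}(S')$. It follows that $\mathrm{ess}(S)$ is the largest essential subset of $S$, and that unions of essential sets are essential.

Each atom $e$ defines a relation $R_e\subseteq A^{V(e)}$ with at most $N$ tuples. A partial assignment *fits* $e$ if it agrees with some tuple of $R_e$ on their common variables. It fits a set of atoms if it fits each member.

We use the following bound of Grohe and Marx [GM]. Let $S\subseteq V(F)$, and let $\rho=\max_\nu\nu(S)$ be its fractional edge cover number. Then at most $N^\rho$ assignments of $S$ fit $F$, and they can be listed in time $f(|\varphi|)N^{\rho+O(1)}$.

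For $1\le i\le q+1$ and an assignment $a$ of all variables of level less than $i$, let $\mathrm{val}_{F,i}(a)$ be the truth value of $Q_iX_i\cdots Q_qX_q\,\theta_F$ at $a$. An atom that $a$ does not fit is false under every extension of $a$. Hence
$$\mathrm{val}_{F,i}(a)=\mathrm{val}_{F^*,i}(a),\tag{5}$$
where $F^*$ is the largest essential subset of $F$ that $a$ fits.

### 4.2 Colours

Let $F$ be essential, and let $P$ be an $i$-component of $F$. Let $D(F,i,P)$ be the set of assignments of $\partial_iP$ that fit **all** of $F$. By Lemma 9, this set has at most $N^w$ elements.

We define a colour $\mathrm{col}_{F,i,P}(a)$ for each $a\in D(F,i,P)$, by downward induction on $i$. For $i=q+1$ there is only one colour. For $i\le q$, put
$$\mathcal M=\{F'\cap P:F'\subseteq F\text{ essential}\}.$$
This family contains $\emptyset$ and is closed under unions. For an assignment $b$ of $V(P)\cap X_i$, the *profile* of the combined assignment $ab$ consists of:

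1. the largest $M\in\mathcal M$ that $ab$ fits;
2. the colours $\mathrm{col}_{F',i+1,P'}(ab|_{\partial_{i+1}P'})$, indexed by all essential $F'\subseteq F$ with $F'\cap P\subseteq M$ and all $(i+1)$-components $P'\subseteq P$ of $F'$.

To see that the colours in item 2 are defined, note that an atom of $F\setminus P$ meets $V(P)$ only inside $\partial_iP$. Since $a$ fits $F$,
$$ab\text{ fits }F\setminus P.\tag{6}$$
As $ab$ also fits $F'\cap P$, it fits $F'$, and so do its restrictions.

Define $\mathrm{col}_{F,i,P}(a)$ to be the set of profiles obtained as $b$ varies. The numbers of possible profiles and colours are bounded by a computable function of $|\varphi|$.

**Lemma 10.** Let $F$ be essential, and let $a$ be an assignment of all variables of level less than $i$ that fits $F$.

- **(a)** If $0\le i\le q$ and $b$ assigns $X_i$, then $\mathrm{val}_{F,i+1}(ab)$ is computable from $\varphi$ and the profiles of $ab$ on the $i$-components of $F$.
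- **(b)** If $1\le i\le q+1$, then $\mathrm{val}_{F,i}(a)$ is computable from $\varphi$ and the colours of $a$ on the $i$-components of $F$.

*Proof.* We use downward induction. Statement (b) holds for $i=q+1$, since then all atoms of $F$ are true at $a$.

Suppose (b) holds for $i+1$. The first entries of the profiles tell us which essential subsets of $F$ are fitted by $ab$. Let $F^*$ be the largest. Each $(i+1)$-component of $F^*$ lies in one $i$-component of $F$, so the second entries give all colours for $F^*$. Now (5) gives (a) for $i$.

The sets $V(P)\cap X_i$, for different $i$-components $P$, are disjoint. So the tuples of profiles obtained as $b$ varies form exactly the Cartesian product of the colours of $a$. Evaluate each tuple by (a), and take the disjunction or conjunction according to $Q_i$. This gives (b) for $i$. ∎

### 4.3 Computing the colours

Suppose all colours at level $i+1$ have been tabulated. Fix $F$, $P$, and a candidate profile with first entry $M$. For every $a\in D(F,i,P)$, we compute the *multiplicity* of this profile, that is, the number of $b$ realising it. The colour of $a$ consists of the profiles of nonzero multiplicity.

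For $M'\in\mathcal M$, the assignment $ab$ fits $M'$ exactly when the largest fitted member of $\mathcal M$ contains $M'$. Möbius inversion in $(\mathcal M,\subseteq)$ therefore gives integers $m(M,M')$ with
$$[\,M\text{ is the largest member fitted by }ab\,]=\sum_{M'\in\mathcal M,\ M'\supseteq M}m(M,M')\,[\,ab\text{ fits }M'\,].$$

So fix $M'\supseteq M$, and write $M'=F''\cap P$ with $F''\subseteq F$ essential. It suffices to compute
$$n(a)=\#\{b:\ ab\text{ fits }M'\text{ and has the colours prescribed by the profile}\}.$$
When $ab$ fits $M'$, all these colours are defined and can be looked up. We may thus treat a missing table entry as a failed test.

The conditions involve $b$ only on $Y=V(M')\cap X_i$. Its other coordinates contribute a known power of $|A|$. We give two ways to compute $n(a)$.

**The adaptive bound.** The set $M'$ is a union of $i$-components of $F''$. Hence $Y$ is a union of connected components of $G_i(F'')$, and only atoms of $M'$ give guards that meet $Y$. By Lemma 9, the resulting guarded graph on $Y$ has adaptive width at most $w$.

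Fix $a$. Fitting an atom $e\in M'$ is then a relation on $V(e)\cap X_i$ with at most $N$ tuples. Each colour test concerns a set $P'\subseteq M\subseteq F''$ that lies within one $(i+1)$-component of $F''$. It therefore depends only on a clique of $G_i(F'')$.

Proposition 7 now computes $n(a)$. Doing this for all of the at most $N^w$ choices of $a$ takes time $f(|\varphi|)N^{O(w\log2w)}$.

**The fractional bound.** Here we treat all $a$ together. Write the conditions as 0/1 factors, with scopes $V(e)\cap(X_0\cup\dots\cup X_i)$ and $\partial_{i+1}P'$. Take an order attaining $\mathrm{fw}(F'')$, and sum out the variables of $Y$ from last to first.

Throughout, any two variables in the scope of a factor are joined in the primal graph of $F''$ by a path whose inner vertices have already been summed out or have level greater than $i$. So when $v$ is summed out, the product of the factors containing $v$ has its scope inside $\mathrm{bag}(v)$.

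Tabulate this product only on the assignments that fit $F''$, and set it to zero elsewhere. There are at most $N^{\mathrm{fw}(\varphi)}$ such assignments. This restriction does not change $n(a)$: every counted $ab$ fits $M'$, and hence fits $F''$ by (6). Finally, evaluate the remaining factors at each $a$. The total time is $f(|\varphi|)N^{\mathrm{fw}(\varphi)+O(1)}$.

Running both methods in parallel gives all colours and multiplicities within the time claimed.

### 4.4 Reading off the answers

To test an assignment of $X_0$, find the largest essential set it fits, using sorted projections of the relations $R_e$. Then apply (5) and Lemma 10(b) with $i=1$.

To count, let $F$ be the largest essential set fitted by the empty assignment. Lemma 10(a) with $i=0$ identifies the tuples of profiles that make $\varphi$ true. Sum the products of their multiplicities, and multiply by $|A|^{|X_0\setminus V(F)|}$. This proves Theorem 1. ∎

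## 5. Proof of Theorem 2

Adding unary atoms to a set $F'$ cannot raise its width above $\max\{1,\mathrm{aw}(F')\}$. So if the supremum is finite, Theorem 1 gives an FPT algorithm. Assume from now on that it is infinite.

### 5.1 Extracting a hard hypergraph

Take a prefix $\Pi$ from $\mathcal C$, and a subfamily $F$ of its edges with $w=\mathrm{aw}(F)>8$. We find a level $j$, a set $Y\subseteq V(F)$, and a graph $G$ on $Y$ such that:

1. all variables of $Y$ have level at most $j$ and quantifier $Q_j$;
2. adjacent vertices of $G$ are joined in the primal graph of $F$ by a path whose inner vertices have level greater than $j$;
3. the nonempty sets $e\cap Y$, for $e\in F$, form a family $H$ of cliques with $\mathrm{aw}(G,H)\ge w/4$.

If $\alpha(F)\ge w/2$, take a suitable $G_j(F)$. Otherwise, by Lemma 9, some boundary $\partial_iP$ has weight at least $w/2$ under an independent weighting. Its variables of one quantifier type have weight at least $w/4$. Let $Y$ be the set of these variables, let $j$ be their largest level, and let $G$ be complete.

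Passing to a component, we may assume $G$ is connected. Let $K$ be the hypergraph with edge set $H\cup E(G)$. Its primal graph is $G$. Halving an independent weighting of $H$ gives one of $K$. So $K$ has adaptive width at least $w/8$.

These hypergraphs $K$ form a recursively enumerable class of unbounded adaptive, and hence submodular, width. Keep a computable subsequence with increasing sizes and widths. Then $(\Pi,F,j,Y,G)$ can be recovered from $K$ by enumeration. By Fact 8, it suffices to reduce conjunctive queries on $K$ to sentences over $(\Pi,F)$.

### 5.2 The reduction

Assume $Q_j=\exists$. Otherwise, carry out the construction for the dual prefix and negate the sentence, which complements the answer.

An instance on $K$ of size $N$ consists of a nonempty domain $A$, a relation $R_e$ on $e\cap Y$ for each $e\in F$, and a binary relation $R_\tau$ for each $\tau\in E(G)$. If $e\cap Y=\emptyset$, take $R_e$ to be true. Fix an element $0\in A$.

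The new structure has universe $A\times E(G)$. Call the two coordinates of an element its *value* and its *label*. Unless stated otherwise, relations refer only to values. If $j<q$, let $s$ be the first variable of the universal block $X_{j+1}$.

**Expressing one binary constraint.** For $\tau=yy'\in E(G)$, choose a shortest path $y=u_0,\dots,u_r=y'$ as in property 2. It is induced, so each $e\in F$ contains at most two of its vertices.

We define formulae $\Phi(a,b,S)$ expressing $S(u_a,u_b)$, for any binary relation $S$ on $A$. If $b=a+1$, use a binary atom for now. Otherwise, let $u_c$ be the variable among $u_{a+1},\dots,u_{b-1}$ that comes first in $\Pi$, and put
$$\Phi(a,b,S)=\begin{cases}\exists u_c\,\bigl(\Phi(a,c,S)\wedge\Phi(c,b,=)\bigr)&\text{if $u_c$ is existential,}\\ \forall u_c\,\bigl(\Phi(a,c,S)\vee\Phi(c,b,\ne)\bigr)&\text{if $u_c$ is universal.}\end{cases}$$

The formula $\Phi(0,r,R_\tau)$ is positive in its atoms. It quantifies each inner vertex once, and its nesting agrees with $\Pi$. Pull out its quantifiers in the order of $\Pi$, and call the resulting matrix $\chi_\tau$.

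**Moving the atoms onto edges of $F$.** Call a variable *idle for $\tau$* if it is neither in $Y$ nor on the path. For each $e\in F$, introduce an atom $\gamma_{\tau,e}$ on $e$. It holds when $R_e$ holds on $e\cap Y$ and all idle variables of $e$ have value 0. At most two variables of $e$ are left unconstrained, so its relation has at most $f(|\Pi|)N^3$ tuples.

For each binary atom $S(u_a,u_{a+1})$ of $\chi_\tau$, choose $e\in F$ containing both variables. Replace the atom by a new atom on $e$ that holds exactly when both $S(u_a,u_{a+1})$ and $\gamma_{\tau,e}$ hold. Call the result $\chi'_\tau$, and put
$$\theta_\tau=\chi'_\tau\wedge\bigwedge_{e\in F}\gamma_{\tau,e}.$$

Fix an assignment of $Y$. Quantify the other variables of $\theta_\tau$ as in $\Pi$, restricting idle variables to value 0. If some $R_e$ fails, $\theta_\tau$ is always false. Otherwise it always agrees with $\chi_\tau$. Thus the quantified formula says exactly that all $R_e$ and $R_\tau$ hold.

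**Combining the constraints.** A restriction of a quantifier to a unary predicate $U$ can be moved into the matrix. Use $U(z)\wedge(\cdots)$ for $\exists z$ and $U(z)\to(\cdots)$ for $\forall z$, nested in prefix order.

Do this in $\theta_\tau$ for its idle variables of level greater than $j$, obtaining $\theta'_\tau$. Form the matrix
$$\bigwedge_{\tau\in E(G)}\bigl(\text{“$s$ has label $\tau$”}\to\theta'_\tau\bigr).$$
If $j=q$, use $\bigwedge_\tau\theta_\tau$ instead. Finally, restrict the variables outside $Y$ of level at most $j$ to value 0 in the same way, and attach the prefix $\Pi$.

The variable $s$ is universal, is quantified before all other variables of level greater than $j$, and ranges over all labels and all values. So the sentence checks every $\tau$. It is true exactly when the instance on $K$ has a solution.

The sentence belongs to $\mathrm{FO}(\mathcal C)$ and depends only on $K$. The structure can be built in FPT time. This proves Theorem 2. ∎

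## 6. Proof of Theorem 4

We use short formulae that compare huge numbers, an idea of Frick and Grohe [FrG], to remove all cycles from the formula graph.

Let $t(0)=1$ and $t(h+1)=2^{t(h)}$. Expand a graph on $\{0,\dots,n-1\}$, with edge relation $E$, by the relation $B(a,b)$ meaning "bit $b$ of $a$ is 1". Let $\mathrm{eq}_0$ be true, and define
$$\begin{aligned}\mathrm{eq}_{h+1}(x,y)={}&\forall x'\bigl(B(x,x')\to\exists y'(B(y,y')\wedge\mathrm{eq}_h(x',y'))\bigr)\\ {}\wedge{}&\forall y''\bigl(B(y,y'')\to\exists x''(B(x,x'')\wedge\mathrm{eq}_h(x'',y''))\bigr).\end{aligned}$$
The 1-bits of a number below $t(h+1)$ have positions below $t(h)$. By induction, for elements $a,b<t(h)$, the formula $\mathrm{eq}_h(a,b)$ holds exactly when $a=b$.

Given a sentence $\psi$ about graphs, form $\psi^h$ as follows:

- replace each atom $x=y$ by $\mathrm{eq}_h(x,y)$;
- replace each atom $E(x,y)$ by $\exists z\,(E(x,z)\wedge\mathrm{eq}_h(z,y))$;
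- rename the variables apart and pass to negation normal form.

Then $|\psi^h|\le|\psi|\,2^{O(h)}$. The two sentences agree on expanded graphs with $n\le t(h)$.

Every binary atom of $\psi^h$ joins a newly introduced variable to its unique *parent*, a variable in whose scope it is quantified. So the formula graph is a forest. Order the variables by alternation depth, extending the nesting order. Parents precede their children, so every bag has at most two elements.

Adler and Weyer prove that $\mathrm{fotw}$ is at most the largest bag size minus one, for any elimination ordering that respects alternation depth [AW, Sections 3.1 and 3.4]. Therefore
$$\mathrm{fotw}(\psi^h)\le1.$$

Given $n$, let $h$ be least with $t(h)\ge n$. Since $n>t(h-1)$, every elementary function of $h$ is $o(\log\log n)$. In both parts we may assume that $s$ is non-decreasing.

**Proof of (a).** Rossman [R] proved that, for each fixed sufficiently large $r$, unbounded fan-in Boolean circuits of size $O(n^{r/4})$ and depth at most $r^{-2}\log n/\log\log n$ cannot decide whether an $n$-vertex graph has an $r$-clique.

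Choose such an $r\ge4k+8$, and let $\psi$ say that there is an $r$-clique. Suppose $\psi^h$ has a $k$-variable equivalent of length at most $s(|\psi^h|)=o(\log\log n)$.

Turn this equivalent into a circuit, with one gate for each subformula and each assignment of the $k$ variables. Hard-wire $B$ and equality. The circuit decides $r$-clique, has depth $o(\log\log n)$, and has $O(n^{k+2})$ wires. This contradicts Rossman's theorem.

**Proof of (b).** Apply the supposed algorithm to $\psi^h$. It evaluates an arbitrary sentence $\psi$ on an $n$-vertex graph in time
$$s\bigl(|\psi|\,2^{O(h)}\bigr)n^{O(1)}\le\bigl(s(|\psi|^2)+s(2^{O(h)})\bigr)n^{O(1)}\le f(|\psi|)\,n^{O(1)}.$$
First-order model checking on graphs is AW[∗]-complete [FG], so FPT = AW[∗]. ∎

The sentences $\psi^h$ have $\mathrm{fw}\le2$. Hence the function $f$ in Theorem 1 cannot be elementary either, unless FPT = AW[∗].
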